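\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\Large\bf On the Onsager threshold for the Euler and transport equations:\\ the optimal relation between temporal and spatial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

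\begin{abstract}
Finite energy weak solutions of the incompressible Euler equations on $\T^d$ that belong to $L^p_tC^\alpha_x$ conserve energy if $\alpha>\max\{\frac13,\frac1p\}$. We prove that this threshold is optimal for all $d\ge2$ and $p\in[1,\infty]$. Below it, conservation and uniqueness fail, and so does uniqueness for the transport equation driven by such a solution. In particular, the time exponent $3$ in Onsager's criterion cannot be lowered. Our solutions can be taken in $C^\beta_{t,x}$, $\beta<\frac13$, and smooth outside a set of times of dimension arbitrarily close to $\frac{2\beta}{1-\beta}$, the value conjectured by De Rosa and Haffter. The result extends to fractional dissipation of order less than one. The proof is a convex integration scheme whose waves solve the equations to arbitrarily high order, except while they are being switched on or off.

\noindent{\bf Keywords:} Euler equations; transport equation; temporal intermittency; convex integration

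\noindent{\bf MR Subject Classification:} 35A02; 35D30; 35Q31; 35Q49
\end{abstract}

\section{Introduction and main results}

We study two equations on $[0,T]\times\T^d$, where $d\ge 2$ and $\T:=\mathbb R/2\pi\mathbb Z$. The first is the transport equation
\begin{equation}\label{TE}
\partial_t\rho+\dv(\rho u)=0,\qquad \dv u=0.
\end{equation}
The second is the incompressible Euler system, in which the velocity transports itself:
\begin{equation}\label{E}
\partial_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u=0.
\end{equation}
Both are understood in the sense of distributions. We ask how much spatial regularity a non-unique solution can gain when its integrability in time is lowered.

For \eqref{TE} with a Sobolev field, the uniqueness theory goes back to DiPerna and Lions \cite{DL}, and the first counterexamples to Modena and Sz\'ekelyhidi \cite{MS}. Cheskidov and Luo \cite{CL21,CL24} discovered that concentration in time allows counterexamples with much better spatial regularity. Wu \cite{Wu} expressed this gain as an inequality between the temporal and spatial exponents, and asked for the optimal relation. In Sobolev classes, much of the linear problem has since been settled by the counterexamples of Bru\`e, Colombo and Kumar \cite{BCK} and the uniqueness theorems of Colombo and Sorella \cite{CS} and Huysmans \cite{Huy}.

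For \eqref{E} the question has remained open. Energy is conserved in $L^3_tC_x^\alpha$ for $\alpha>\frac13$ \cite{CET}. The program of De Lellis and Sz\'ekelyhidi \cite{DS} led to non-conservative solutions for every $\alpha<\frac13$, obtained by Isett \cite{Is} in three dimensions (see also \cite{BDSV}) and by Giri and Radu \cite{GR} in two. Spatially intermittent solutions near the same threshold were constructed by Novack and Vicol \cite{NV}. The time exponent is less well understood. Cheskidov and Luo \cite{CL22} reached $L^p_tC_x^{1/3}$ for $p<\frac32$, and the sharp time integrability is recorded as open in \cite[Section 1.1]{Huy}.

Our first theorem gives the threshold for every time exponent.

\begin{theorem}\label{thm1}
Let $d\ge2$, $p\in[1,\infty]$, $\alpha\in(0,1)$, and $X:=L^\infty_tL^2_x\cap L^p_tC^\alpha_x$.
\begin{enumerate}[(i).]
\item If $\alpha>\max\{\frac13,\frac1p\}$, every solution $u\in X$ of \eqref{E} conserves energy. Moreover, for every divergence-free $u\in X$, solutions of \eqref{TE} are unique in $X$.
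\item If $\alpha<\max\{\frac13,\frac1p\}$, there are continuous $u,\rho\in X$ solving \eqref{E} and \eqref{TE} which both vanish near $t=0$ and are both nonzero at $t=T$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is the argument of \cite{CET} combined with interpolation. The main assertion is (ii) for $\frac13\le\alpha<\frac1p$. It gives non-conservative Euler flows in $L^p_tC^{1/3}_x$ for every $p<3$, and in $L^2_tC^\alpha_x$ for every $\alpha<\frac12$. We do not treat the borderline $\alpha=\max\{\frac13,\frac1p\}$. For \eqref{TE}, the point of (ii) is that the drift is an Euler flow. See \cite{ACM,CCS} for constructions with a freely chosen H\"older drift, and \cite{BSW} for anomalous dissipation of scalars along Euler flows of regularity below $\frac13$.
\end{remark}

Part (ii) comes from a more precise statement about the set of singular times. De Rosa and Haffter \cite{DH} showed that, for a non-conservative $C^\beta$ Euler flow, this set has Hausdorff dimension at least $\frac{2\beta}{1-\beta}$, and they conjectured that this bound is sharp. Their construction, for $d=3$, gives upper bounds arbitrarily close to $\frac12+\frac{\beta}{1-\beta}$. We close this gap.

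\begin{theorem}\label{thm2}
Let $d\ge2$, $0<\beta<\frac13$ and $\frac{2\beta}{1-\beta}<r<1$. There are $u,\rho\in C^\beta([0,T]\times\T^d)$ solving \eqref{E} and \eqref{TE} which both vanish near $t=0$ and are both nonzero at $t=T$. They are smooth for $t$ outside a compact set $\cB$ with $\mathcal H^r(\cB)=0$, and
\begin{equation}\label{lip}
\int_0^T\big(\|\nabla u(t)\|_\infty+\|\nabla\rho(t)\|_\infty\big)^{1-r}\,\mathrm dt<\infty.
\end{equation}
\end{theorem}

\begin{remark}
The range of $r$ is also optimal for \eqref{lip}. If \eqref{lip} held with $0<r<\frac{2\beta}{1-\beta}$, interpolation would give $u\in L^3_tC^\alpha_x$ with $\alpha=\beta+\frac{(1-r)(1-\beta)}3>\frac13$, and energy would be conserved.
\end{remark}

The construction survives the addition of a dissipative term.

\begin{theorem}\label{thm3}
Let $0<\omega<1$ and $\cL:=(-\Delta)^{\omega/2}$. If $\beta<\min\{\frac13,1-\omega\}$, then Theorem~\ref{thm2} also holds for the system
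\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)+\nabla P+\cL u=0,\qquad \dv u=0,\qquad \partial_t\rho+\dv(\rho u)+\cL\rho=0.
\end{equation}
\end{theorem}

\begin{remark}
The scale-invariant H\"older exponent of \eqref{NS} is $1-\omega$. Thus, for $\omega\ge\frac23$, uniqueness fails in every supercritical H\"older space. For $\beta,r$ small, the solutions lie in the energy class $L^\infty_tL^2_x\cap L^2_tH_x^{\omega/2}$. Since they start from zero, our solutions do not satisfy the energy inequality. For non-uniqueness under that inequality when $d=3$ and $\omega<\frac23$, see \cite{CDD,DR}.
\end{remark}

\subsection{Ideas of the proof}

Our approximate solutions are exact Euler flows with finitely many jumps in time. Each jump is replaced by a sequence of shear waves of higher frequency, which we call pulses. The replacement of impulses by impulses of higher frequency goes back to Shnirelman \cite{Sh}. Restarting the exact flow on short intervals is Isett's gluing \cite{Is}, in the form of \cite{BDSV}; it was used to localize singular times in \cite{BCV,DH}. As in \cite{GR}, waves with different directions act at different times. Two further points give the sharp exponents.
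\begin{itemize}
\item A standard perturbation leaves an error throughout its lifetime, and concentrating this error in time increases its size. We instead solve the coupled equations for the mean flow, the phase and the wave profile to arbitrarily high order. Incompressibility removes the large frequency from these equations, so finitely many Picard iterations suffice. This is in the spirit of large amplitude geometric optics \cite{Che}. A significant error then occurs only while a pulse is switched on or off.
\item We allow jumps of very different frequencies at the same stage. The switching replaces one jump at frequency $\lambda$ by about $(\mu/\lambda)^{2\beta}$ jumps at frequency $\mu$. All other jumps are so small that they can be assigned a much higher frequency, and they do not affect the count. This leads to about $\lambda^{2\beta}$ jumps at frequency $\lambda$, each needing a time $\lambda^{\beta-1}$, and hence to the dimension $\frac{2\beta}{1-\beta}$.
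\end{itemize}

\subsection{Notations}
\begin{itemize}
\item Repeated spatial indices are summed, $(\dv S)_i=\partial_lS_{il}$, and $((\nabla v)^Tw)_i=w_j\partial_iv_j$. The operator $\Delta^{-1}$ annihilates constants. A \emph{velocity field} is divergence-free and has zero spatial mean.
\item A \emph{profile} is a smooth function $F(x,\theta)$ on $\T^d\times\T$, possibly depending on time. Its mean in $\theta$ is $\langle F\rangle$. If $\langle F\rangle=0$, then $\partial_\theta^{-1}F$ is its primitive with zero mean. The symbols $\nabla,\dv,\Delta$ act only on $x$.
\item For a fixed $\kappa\in(0,1)$, an integer $n\ge0$ and $\nu\ge1$, we put
\[
\|F\|_{n,\nu}:=\max_{|j|+l\le n}\nu^{-|j|}\|\partial_x^j\partial_\theta^lF\|_{C^\kappa}.
\]
Functions of $x$ are regarded as profiles independent of $\theta$. These norms are taken at a fixed time.
\item Constants implicit in $\lesssim$ may depend on $d$, the fixed exponents and the number of derivatives. They never depend on the frequencies $\lambda,\nu,\mu$.
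\end{itemize}

\paragraph{Overview of the paper.} Section~\ref{s2} reduces Theorems~\ref{thm1} and~\ref{thm2} to a proposition about a single jump. Section~\ref{s3} contains the tools, and Section~\ref{s4} proves the proposition. Dissipation is added in Section~\ref{s5}.

\section{Main Proposition and Proofs of Theorems~\ref{thm1} and~\ref{thm2}}\label{s2}

We shall prove the following approximation theorem.

\begin{theorem}\label{approx}
Let $d\ge2$, $0<\beta_0<\frac13$, $\frac{2\beta_0}{1-\beta_0}<r<1$ and $\epsilon>0$. Let $\tilde u$ be a smooth velocity field on $[0,T]\times\T^d$ that solves \eqref{E} near $t=0$ and near $t=T$. Then \eqref{E} has a solution $u\in C^{\beta_0}([0,T]\times\T^d)$ with the following properties.
\begin{enumerate}[(i).]
\item $u$ is smooth for $t$ outside a compact set $\cB$ with $\mathcal H^r(\cB)=0$.
\item $\int_0^T\|\nabla u\|_\infty^{1-r}\,\mathrm dt<\infty$.
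\item $u=\tilde u$ near $t=0$ and $t=T$, and $\sup_t\|u-\tilde u\|_{H^{-1}}\le\epsilon$.
\item If $d\ge3$ and $\tilde u$ is independent of $x_d$, then so is $u$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof of Theorem~\ref{thm2}.}
Apply Theorem~\ref{approx} in dimension $d+1$, with $\beta_0=\beta$, to
\[
\tilde u=c(t)(\sin x_2,0,\dots,0,\sin x_2),
\]
where $c$ is smooth, $c=0$ near $0$ and $c=1$ near $T$. The resulting solution is independent of $x_{d+1}$. Hence its first $d$ components solve \eqref{E} on $\T^d$, and its last component solves \eqref{TE}.\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm1}.}
For (ii), if $\alpha<\frac13$ we take $\beta=\alpha$ in Theorem~\ref{thm2}. Otherwise $\alpha p<1$, and we take $r=1-\alpha p$ and $\beta$ small. The claim then follows from \eqref{lip} and $\|f\|_{C^\alpha}\lesssim\|f\|_\infty+\|f\|_\infty^{1-\alpha}\|\nabla f\|_\infty^\alpha$.

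For (i), replace $p$ by $\min\{p,3\}$, so that $\alpha p>1$. Let $\rho\in X$ solve \eqref{TE}. Denote spatial mollification at length $\ell$ by a subscript, and put $w(t)=\sup_{|y|\le\ell}\|\rho(t,\cdot+y)-\rho(t)\|_2$. Then
\[
\Big|\frac12\frac{\mathrm d}{\mathrm dt}\|\rho_\ell\|_2^2\Big|
=\Big|\int\nabla\rho_\ell\cdot\big((u\rho)_\ell-u_\ell\rho_\ell\big)\Big|
\lesssim\ell^{\alpha-1}\|u\|_{C^\alpha}w^2
\lesssim\ell^{\alpha p-1}\|u\|_{C^\alpha}\|\rho\|_{C^\alpha}^{p-1}\|\rho\|_2^{3-p}.
\]
The right side tends to zero in $L^1_t$. So $\|\rho\|_2$ is conserved, and uniqueness follows by linearity. For \eqref{E}, use the same computation with $\rho=u_i$ and sum over $i$; the pressure drops out.\qed

\medskip
A \emph{broken solution} is a velocity field, right-continuous in time, with finitely many marked interior times called \emph{breaks}. On each interval between them it agrees with a solution of \eqref{E} that is smooth on the closed interval. Given parameters $\beta,\sigma,\kappa,K$, we say that a break $t_0$ has \emph{level} $\lambda$ if its \emph{window} $I=[t_0,t_0+\lambda^{\beta-1}]$ lies in the time domain, contains no other break, and
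\begin{gather}
\sup_{t\in I}\|\nabla u(t)\|_{K,\lambda}\le\lambda^{1-\beta},\label{J1}\\
u(t_0)-u(t_0-)=\dv Z_{\rm old},\qquad Z_{\rm old}\text{ skew-symmetric},\qquad\|Z_{\rm old}\|_{K,\lambda}\le\lambda^{-1-\beta-\sigma}.\label{J2}
\end{gather}
Windows of distinct breaks are automatically disjoint.

\begin{proposition}\label{main}
Let $0<\beta<\frac13$, $1<b<2$ and $2\beta b<s<1-\beta$. There are $\sigma\in(0,\frac{1-\beta}2)$, $\kappa\in(0,1)$, $K\in\mathbb N$ and $\lambda_0\ge2$, depending only on $d,\beta,b,s$, with the following property.

Let $u$ be a broken solution with a break $t_0$ of level $\lambda\ge\lambda_0$ and window $I$. Then there is a broken solution $u^1$, equal to $u$ outside the first half of $I$, in which $t_0$ is replaced by breaks of levels $\lambda_i$ whose windows lie in $I$. These levels satisfy
\begin{equation}\label{count}
\lambda_i\ge\lambda^b,\qquad\sum\nolimits_i\lambda_i^{-s}\le\tfrac12\lambda^{-s},
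\end{equation}
and on $I$ we have
\begin{equation}\label{incr}
\|u^1-u\|_\infty\le\lambda^{-b\beta},\qquad\|\nabla u^1\|_\infty\le\lambda^{b(1-\beta)},\qquad\|u^1-u\|_{H^{-1}}\le\lambda^{-1}.
\end{equation}
If $d\ge3$ and $u$ is independent of $x_d$, then so is $u^1$.
\end{proposition}

We say that a velocity field $U$ has \emph{defect} $F$ if, for some pressure $P$,
\[
\partial_tU+U\cdot\nabla U+\nabla P=\dv F.
\]
The matrix field $F$ need not be symmetric.

\medskip
\noindent\textbf{Proof of Theorem~\ref{approx}.}
Choose $\beta>\beta_0$ and $s>2\beta$ with $s<r(1-\beta)$. Then choose $b\in(1,2)$ so close to $1$ that $2\beta b<s$ and
\begin{equation}\label{bchoice}
b(1-r)(1-\beta)+\beta-1\le-s.
\end{equation}

\emph{The first broken solution.} The field $\tilde u$ has a smooth defect supported in some $[T_1,T_2]\subset(0,T)$. For large $\Lambda$, consider $U(t)=\Lambda^{-1/2}\tilde u(\Lambda^{-1/2}t)$ on $[0,\Lambda^{1/2}T]$. It satisfies $\|\nabla U\|_{K,\Lambda}\lesssim\Lambda^{-1/2}$, and its defect satisfies $\|F\|_{K,\Lambda}\lesssim\Lambda^{-1}$, with constants depending on $\tilde u$.

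Divide $[\Lambda^{1/2}T_1,\Lambda^{1/2}T_2]$ into intervals of length between $2\Lambda^{\beta-1}$ and $3\Lambda^{\beta-1}$. On each of them, replace $U$ by the Euler flow that agrees with it at the left endpoint. By Lemma~\ref{glue} below, this gives a broken solution $u_0$ with
\[
\|\nabla u_0\|_{K,\Lambda}\lesssim\Lambda^{-1/2},\qquad U-u_0=\dv Z,\qquad \|Z\|_{K,\Lambda}\lesssim\Lambda^{\beta-2},
\]
where $Z$ is skew-symmetric. Since $2\beta+\sigma<1$, all breaks have level $\Lambda$ when $\Lambda$ is large.

\emph{The iteration.} Obtain $u_{q+1}$ by applying Proposition~\ref{main} to every break of $u_q$. These modifications do not interfere with each other. The levels $\lambda_{q,i}$ of the breaks of $u_q$ satisfy
\begin{equation}\label{sum}
\lambda_{q,i}\ge\Lambda^{b^q},\qquad\sum\nolimits_i\lambda_{q,i}^{-s}\le C_\Lambda2^{-q}.
\end{equation}
By \eqref{J1}, \eqref{incr} and interpolation, $\sup_t\|u_{q+1}-u_q\|_{C^{\beta_0}}\lesssim\Lambda^{-(\beta-\beta_0)b^{q+1}}$. Hence $u_q$ converges in $C^{\beta_0}_x$, uniformly in time, to a field $u$. The jumps of $u_q$ tend to zero uniformly, so $u$ is continuous.

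In distributions, $u_q$ solves \eqref{E} with a force that is the sum of its jumps times Dirac masses in time. By \eqref{J2}, the pairing of this force with a test field is at most $C\sum_i\lambda_{q,i}^{-1}$, which tends to zero. So $u$ solves \eqref{E}. The Leray projector is bounded on $C^{\beta_0}$, so the equation gives $\|\partial_tu_\ell\|_\infty\lesssim\ell^{\beta_0-1}$. Also $\|u-u_\ell\|_\infty\lesssim\ell^{\beta_0}$. Taking $\ell=|t-t'|$ shows that $u$ is $C^{\beta_0}$ in time.

Let $\cB_q$ be the union of the windows of $u_q$. These compact sets decrease, and we put $\cB=\bigcap_q\cB_q$. Outside $\cB_q$ we have $u=u_q$, which is smooth there. A window of level $\lambda$ satisfies $|I|^r\le\lambda^{-s}$, so \eqref{sum} gives $\mathcal H^r(\cB)=0$. On $\cB_q\setminus\cB_{q+1}$ we have $u=u_{q+1}$. Therefore \eqref{incr} and \eqref{bchoice} give
\[
\int_{\cB_0}\|\nabla u\|_\infty^{1-r}\,\mathrm dt\le\sum_{q,i}\lambda_{q,i}^{b(1-\beta)(1-r)+\beta-1}\le\sum_{q,i}\lambda_{q,i}^{-s}<\infty.
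\]
Outside $\cB_0$ the gradient is bounded. Finally, $u=U$ near both ends of the time interval, and $\|u-U\|_{H^{-1}}\lesssim\Lambda^{-1}$. The solution $\Lambda^{1/2}u(\Lambda^{1/2}t)$ has properties (i)--(iv) when $\Lambda$ is large.\qed

\section{Technical tools}\label{s3}

\subsection{Anti-divergence operators and basic inequalities}

For a vector field $y$ and a matrix field $S$, define the skew-symmetric matrices
\[
(\cS y)_{il}:=\Delta^{-1}(\partial_ly_i-\partial_iy_l),\qquad\cT S:=\cS\dv S.
\]
The operator $\cS$ annihilates gradients. If $y$ has zero mean, then $y-\dv\cS y=\nabla\Delta^{-1}\dv y$. In particular, $\dv S$ and $\dv\cT S$ differ by a gradient. If $Z$ is skew-symmetric, then $\dv Z$ is a velocity field.

By Schauder's estimate, $\nabla\Delta^{-1}$, $\nabla^2\Delta^{-1}$, $\cS$ and $\cT$ are bounded on $C^\kappa(\T^d)$. They commute with derivatives, so they are bounded for $\|\cdot\|_{n,\nu}$ uniformly in $\nu$. These norms decrease as $\nu$ increases, and
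\begin{equation}\label{basic}
\|FG\|_{n,\nu}\lesssim\|F\|_{n,\nu}\|G\|_{n,\nu},\qquad
\|f\|_{n,\nu}\lesssim\nu^\kappa\max_{j\le n+1}\nu^{-j}\|\nabla^jf\|_\infty\quad\text{for }f=f(x).
\end{equation}

Fix an even $\vartheta\in C_c^\infty(\{|\zeta|<\frac14\})$ equal to $1$ near the origin, and let $\cM_\nu$ be the Fourier multiplier $\vartheta(\zeta/\nu)$. All moments of positive order of its kernel vanish. Differentiation of the kernel and Taylor's formula give, for $\nu\ge\lambda$,
\begin{equation}\label{moll}
\|\cM_\nu f\|_{n,\nu}\lesssim\|f\|_{C^\kappa},\qquad\|f-\cM_\nu f\|_{n,\nu}\lesssim(\lambda/\nu)^n\|f\|_{n,\lambda}.
\end{equation}

\subsection{Transport estimates and gluing}

The next two lemmas are versions of estimates in \cite{BDSV}.

\begin{lemma}\label{transport}
Let $v$ be a smooth velocity field and $D_t=\partial_t+v\cdot\nabla$. For a profile $F$ and $t\ge t_1$,
\begin{equation}\label{tr}
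\|F(t)\|_{n,\nu}\lesssim\exp\Big(C\int_{t_1}^t\|\nabla v\|_{n,\nu}\Big)\Big(\|F(t_1)\|_{n,\nu}+\int_{t_1}^t\|D_tF\|_{n,\nu}\Big).
\end{equation}
For a matrix field $S$,
\begin{equation}\label{comm}
\|D_t\cT S-\cT D_tS\|_{n,\nu}\lesssim\|\nabla v\|_{n,\nu}\|S\|_{n,\nu}.
\end{equation}
If $Z$ is skew-symmetric and $z=\dv Z$, then
\begin{equation}\label{ident}
D_tz+z\cdot\nabla(v+z)=\dv\big(D_tZ+\cN(v,Z)\big),\qquad\cN(v,Z)_{il}:=Z_{jl}\partial_j(v_i+z_i)-Z_{ij}\partial_jv_l.
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$, \eqref{tr} follows by integration along the flow of $v$, whose Lipschitz constant is at most $\exp(C\int\|\nabla v\|_\infty)$. For $n>0$, differentiate the equation. The additional terms are bounded by $C\|\nabla v\|_{n,\nu}\|F\|_{n,\nu}$, and Gr\"onwall's inequality applies.

Since $\dv v=0$, we have
\begin{equation}\label{oneder}
\partial_l(v\cdot\nabla f)=v\cdot\nabla\partial_lf+\partial_m(f\partial_lv_m).
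\end{equation}
Skew-symmetry gives $z\cdot\nabla f=\partial_l(Z_{jl}\partial_jf)$. These two identities prove \eqref{ident}.

For \eqref{comm}, it suffices to treat $g=\Delta^{-1}\partial_i\partial_jf$ with $i,j$ fixed. The field $y=\nabla g-(\partial_jf)\nabla x_i$ is divergence-free with zero mean. Hence $y=\dv H$ with $H=\cS y$, and $\|H\|_{n,\nu}\lesssim\|f\|_{n,\nu}$. Using \eqref{oneder} twice, we find
\[
\Delta(v\cdot\nabla g)-\partial_i\partial_j(v\cdot\nabla f)=\partial_l\partial_m(g\partial_lv_m)-\partial_i\partial_m(f\partial_jv_m)+\partial_m(y\cdot\nabla v_m).
\]
The last term equals $\partial_m\partial_k(H_{lk}\partial_lv_m)$. Apply $\Delta^{-1}$ and \eqref{basic}.
\end{proof}

We use the classical local theory of \eqref{E}: smooth data have a unique smooth solution, which continues as long as $\|\nabla u\|_\infty$ stays bounded.

\begin{lemma}\label{glue}
Let $U$ be a velocity field with defect $F$ on $J=[t_1,t_2]$, continuous and piecewise smooth in time and smooth in space. Suppose that $\sup_J\|\nabla U\|_{n,\mu}\le H$ and $|J|H\le c$, where $c=c(d,n,\kappa)$ is small. Then the Euler flow $u$ with $u(t_1)=U(t_1)$ exists on $J$, and there
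\[
\|\nabla u\|_{n,\mu}\lesssim H,\qquad\|\cS(U-u)\|_{n,\mu}\lesssim\int_J\|F\|_{n,\mu}\,\mathrm dt.
\]
\end{lemma}

\begin{proof}
Let $D_t=\partial_t+u\cdot\nabla$. Differentiating \eqref{E} gives
\[
D_t\partial_ju_i=-\partial_ju_l\,\partial_lu_i+\partial_i\partial_j\Delta^{-1}(\partial_lu_k\,\partial_ku_l).
\]
By \eqref{tr}, the function $h=\|\nabla u\|_{n,\mu}$ satisfies $h(t)\lesssim e^{C\int_{t_1}^t h}(H+\int_{t_1}^t h^2)$. A continuity argument gives $h\lesssim H$ and existence on $J$.

Put $Z=\cS(U-u)$, so that $\dv Z=U-u$ and $\cT Z=Z$. Subtract the two equations, use \eqref{ident} and apply $\cS$. This gives $\cT D_tZ=\cT(F-\cN(u,Z))$. By \eqref{comm}, $\|D_tZ\|_{n,\mu}\lesssim\|F\|_{n,\mu}+H\|Z\|_{n,\mu}$. Now use \eqref{tr} and $Z(t_1)=0$, and absorb the last term.
\end{proof}

\subsection{Building blocks}\label{blocks}

Let $\mu\in\mathbb N$ and $k\in\mathbb Z^d$. Let $\phi$ be a smooth phase such that $\phi-k\cdot x$ is periodic and $\xi:=\nabla\phi$ does not vanish. For a profile $F$, put
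\[
[F](x):=F(x,\mu\phi(x)),\qquad\cD:=\xi\partial_\theta+\mu^{-1}\nabla.
\]
Then $[F]$ is periodic, $\nabla[F]=\mu[\cD F]$ and $\mu\langle\cD F\rangle=\nabla\langle F\rangle$. The components of $\cD$ commute because $\xi$ is a gradient. We split
\[
\cD\cdot\cD=L+B,\qquad L:=|\xi|^2\partial_\theta^2,\qquad B:=\mu^{-1}(2\xi\cdot\nabla+\dv\xi)\partial_\theta+\mu^{-2}\Delta.
\]
Both operators preserve profiles with zero mean in $\theta$, and $L$ is invertible on them.

Fix an integer $m\ge2$. To a vector profile $V$ with $\langle V\rangle=0$ we associate
\begin{equation}\label{defs}
\begin{gathered}
G:=L^{-1}\sum_{j=0}^{m-1}(-BL^{-1})^jV,\qquad R:=-(-BL^{-1})^mV,\qquad q:=\cD\cdot G,\\
\Psi_{il}:=\cD_lG_i-\cD_iG_l,\qquad W_i:=\cD_l\Psi_{il},\qquad Q:=W\cdot\nabla W-(\partial_\theta^{-1}\dv W)\,\partial_\theta W.
\end{gathered}
\end{equation}

\begin{lemma}\label{algebra}
We have $\langle W\rangle=0$ and
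\[
W=V+R-\cD q,\qquad[W]=\mu^{-1}\dv[\Psi],\qquad[W]\cdot\nabla[W]=[Q],\qquad\langle Q\rangle=\dv\langle W\otimes W\rangle.
\]
\end{lemma}

\begin{proof}
The sum telescopes to give $(L+B)G=V+R$. This proves the first identity, and the second is the chain rule. Since $\Psi$ is skew-symmetric, $\cD\cdot W=0$. As $\langle W\rangle=0$ by construction, this means $\mu\,\xi\cdot W=-\partial_\theta^{-1}\dv W$. Hence $Q=\mu W\cdot\cD W=\mu\cD_l(W_lW)$, which gives the last two identities.
\end{proof}

The formula for $Q$ in \eqref{defs} contains no positive power of $\mu$. This cancellation lets us follow a wave for much longer than its own turnover time.

\section{Proof of Proposition~\ref{main}}\label{s4}

\subsection{Parameters and mollification}

Since $2\beta b<s$, we can fix $\gamma>0$ so small that
\begin{equation}\label{sigma}
\sigma:=2\beta(b-1)+5\gamma\quad\text{satisfies}\quad b\sigma+2\gamma\le s(b-1).
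\end{equation}
In particular, $\sigma<\frac s2<\frac{1-\beta}2$ and $2\gamma<b-1$. Put $\kappa=\gamma/2$ and $M=8/s$, and fix an integer $K\ge(M+3)/\gamma$. Define
\begin{gather*}
\delta=\lambda^{-\gamma},\qquad\nu=\lambda^{1+\gamma},\qquad\mu=\lceil\lambda^b\rceil,\qquad\lambda_*=\lambda^{4/s},\\
\tau=\delta\lambda^{\beta-1},\qquad\tau'=\mu^{\beta-1+\sigma},\qquad\eta_0=\lambda^{-1-\beta-\sigma},\qquad a_0=(\eta_0/\tau)^{1/2}=\delta^2\lambda^{-b\beta}.
\end{gather*}
A pulse will have frequency $\mu$, amplitude at most of order $a_0$, and duration $\tau$. It is switched on and off in time $\tau'$. From \eqref{sigma} and $s<1-\beta$ we obtain
\begin{gather}
\nu/\mu\le\delta,\qquad a_0\nu\le\delta/\tau,\qquad\eta_0\nu^2\le\delta/\tau,\qquad\tau'\le\delta\tau,\label{par1}\\
\lambda^{1-\beta}=\delta/\tau\le\delta\mu^{1-\beta},\qquad a_0\mu^\kappa\lesssim\delta\mu^{-\beta},\qquad\mu^{\sigma-s}\le\delta^2\lambda^{-s}.\label{par2}
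\end{gather}

In this section, $F=O(h)$ means that $\sup_t\|F\|_{n,\nu}\le C_nh$ for every $n$, with $C_n$ independent of $\lambda$ and $u$. We take $\lambda_0$ large finitely many times.

On $I$, put $v=\cM_\nu u$ and $D_t=\partial_t+v\cdot\nabla$. Since $u$ has zero mean, \eqref{J1} implies $\|u\|_{K,\lambda}\lesssim\lambda$. By \eqref{moll},
\begin{equation}\label{v}
v=O(\lambda),\qquad\nabla v=O(\delta/\tau),\qquad\|u-v\|_{K,\nu}+\|Z_{\rm old}-\cM_\nu Z_{\rm old}\|_{K,\nu}\lesssim\lambda\delta^K\le\lambda^{-M}.
\end{equation}
In particular, the exponential in \eqref{tr} is bounded on intervals of length $\lesssim\tau$. The field $v$ has defect
\[
F_v=v\otimes v-\cM_\nu(u\otimes u)=(v\otimes v-u\otimes u)+(1-\cM_\nu)(u\otimes u).
\]
The second expression gives $\|F_v\|_\infty\lesssim\lambda^2\delta^K$. The first shows that the spectrum of $F_v$ lies in $\{|\zeta|\le\nu\}$. Bernstein's inequality and \eqref{basic} therefore give $F_v=O(\lambda^{-M})$.

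Let $N=d(d+1)/2$. Fix $e_1,\dots,e_N\in\mathbb Z^d$ such that the matrices $e_j\otimes e_j$ form a basis of the symmetric matrices. Fix nonzero $k_j\in\mathbb Z^d$ with $k_j\cdot e_j=0$. If $d\ge3$, we choose each $k_j$ with last component zero. Every operation below then preserves independence of $x_d$.

\subsection{Construction of a pulse}

Let $J=[t_1,t_1+\tau]\subset I$. Choose a smooth $\chi\colon\mathbb R\to[0,1]$ with
\[
\operatorname{supp}\chi\subset[t_1+\tfrac12\tau',\,t_1+\tau-\tfrac12\tau'],\qquad\chi=1\text{ on }[t_1+\tau',\,t_1+\tau-\tau'],\qquad|\chi'|\lesssim1/\tau'.
\]

\begin{lemma}\label{pulse}
Let $0<\eta\le\eta_0$, and let $(e,k)$ be one of the pairs $(e_j,k_j)$. Let $Z_{\rm in}=O(1)$ be skew-symmetric, and let $A=O(1)$ be a scalar function with $D_tA=0$ on $J$. Then there are a smooth skew-symmetric $Z=O(1)$ with $Z(t_1)=Z_{\rm in}$, and a smooth velocity field $U$ with defect $F$ on $J$, such that $U=v+\eta\dv Z$ at both endpoints of $J$ and
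\begin{gather}
D_tZ=-\tau^{-1}\chi^2\,\cT(A^2e\otimes e)+O(\delta/\tau),\label{pZ}\\
\|U-v\|_\infty\lesssim\delta\mu^{-\beta},\qquad\|U-v\|_{H^{-1}}\lesssim\lambda^{-1-\beta},\qquad\|\nabla U\|_{K,\mu}\lesssim\delta\mu^{1-\beta},\label{pU}\\
\|F\|_{K,\mu}\lesssim|\chi'|\,\delta\mu^{-1-\beta}+\lambda^{-M}.\label{pF}
\end{gather}
\end{lemma}

The proof occupies this subsection and the next two. Put $a=(\eta/\tau)^{1/2}\le a_0$. Let $\phi_0$ solve $D_t\phi_0=0$ with $\phi_0(t_1)=k\cdot x$. Since $D_t\nabla\phi_0=-(\nabla v)^T\nabla\phi_0$, estimate \eqref{tr} and Gr\"onwall's inequality give $\nabla\phi_0=k+O(\delta)$.

The unknown is a triple $Y=(Z,\varphi,V)$. Here $Z(t,x)$ is skew-symmetric, $\varphi(t,x)$ is scalar, and $V(t,x,\theta)$ is a vector profile with $\langle V\rangle=0$. The triple determines a mean flow and a phase,
\[
z=\eta\dv Z,\qquad\bar u=v+z,\qquad\phi=\phi_0+\nu^{-1}\varphi,\qquad\xi=\nabla\phi,
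\]
and then the profiles in \eqref{defs}. The integer $m$ will be fixed in Section~\ref{defect}, independently of $\lambda$. We solve approximately the system $D_tY=\Phi(Y)$ given by
\begin{align}
D_tZ&=-\eta^{-1}\cT\cN(v,\eta Z)-\tau^{-1}\chi^2\,\cT\langle W\otimes W\rangle,\label{sys1}\\
D_t\varphi&=-\nu\,z\cdot\xi,\label{sys2}\\
D_tV&=-z\cdot\nabla V-W\cdot\nabla\bar u-(\nabla\bar u)^T\cD q-a\chi\,(Q-\langle Q\rangle).\label{sys3}
\end{align}
Its first right side is skew-symmetric, and its third has zero mean in $\theta$.

Call $Y$ \emph{admissible} if $Y=O(1)$ and $|\xi|\ge\frac12$. For such $Y$, the operators $\cD$ and $L^{-1}$ preserve the bound $O(1)$, while $B$ sends $O(1)$ to $O(\nu/\mu)$. By \eqref{par1},
\begin{equation}\label{sizes}
\Psi,\ q,\ W=O(1),\qquad R=O(\delta^m),\qquad\nu z,\ \nabla\bar u,\ aQ=O(\delta/\tau).
\end{equation}
Consequently
\begin{equation}\label{Phi}
\Phi_1(Y)=-\tau^{-1}\chi^2\,\cT\langle W\otimes W\rangle+O(\delta/\tau),\qquad\Phi_2(Y),\ \Phi_3(Y)=O(\delta/\tau).
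\end{equation}

Now let $Y,\tilde Y$ be admissible, with $Z-\tilde Z=O(h_1)$ and $(\varphi-\tilde\varphi,V-\tilde V)=O(h_2)$. Then $\xi-\tilde\xi$ and $|\xi|^{-2}-|\tilde\xi|^{-2}$ are $O(h_2)$. Each term of $\Phi$ is multilinear in $Z,\xi,|\xi|^{-2},V$, and $W$ does not depend on $Z$. Replacing one factor at a time in the estimates above gives
\begin{equation}\label{Lip}
\Phi_1(Y)-\Phi_1(\tilde Y)=O\Big(\frac{\delta h_1+h_2}\tau\Big),\qquad\Phi_i(Y)-\Phi_i(\tilde Y)=O\Big(\frac{\delta(h_1+h_2)}\tau\Big),\quad i=2,3.
\end{equation}

Let $Y_0=(Z_0,0,V_0)$, where
\[
D_tZ_0=0,\qquad Z_0(t_1)=Z_{\rm in},\qquad V_0=\sqrt2\,A\,e\cos\theta.
\]
Thus $D_tY_0=0$. For $0\le j\le2m$, define $Y_{j+1}$ by the linear transport problem
\[
D_tY_{j+1}=\Phi(Y_j),\qquad Y_{j+1}(t_1)=Y_0(t_1).
\]
By \eqref{tr}, \eqref{Phi} and induction,
\begin{equation}\label{iter}
Z_j=O(1),\qquad\varphi_j=O(\delta),\qquad V_j=V_0+O(\delta).
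\end{equation}
Hence $\xi_j=k+O(\delta)$, and all these finitely many iterates are admissible for large $\lambda$. Each iteration uses more derivatives of the previous one. This is harmless because the mollified data are controlled to all orders. A second induction, using \eqref{Lip}, gives
\[
Z_{j+1}-Z_j=O(\delta^{j/2}),\qquad(\varphi_{j+1}-\varphi_j,\,V_{j+1}-V_j)=O(\delta^{(j+1)/2}).
\]
From now on $Y:=Y_{2m+1}$. By \eqref{Lip},
\begin{equation}\label{resid}
D_tY=\Phi(Y)+O(\delta^m/\tau).
\end{equation}
We define
\begin{equation}\label{U}
U:=\bar u+a\chi[W]=v+\dv\big(\eta Z+a\mu^{-1}\chi[\Psi]\big).
\end{equation}
This is a velocity field, and it equals $v+\eta\dv Z$ at both endpoints of $J$.

\subsection{Estimates on the perturbation}

By \eqref{iter} and $k\cdot e=0$,
\[
q=|k|^{-2}\partial_\theta^{-1}(k\cdot V_0)+O(\delta)=O(\delta).
\]
Lemma~\ref{algebra} then gives $W=V_0+O(\delta)$, so $\langle W\otimes W\rangle=A^2e\otimes e+O(\delta)$. Together with \eqref{Phi} and \eqref{resid}, this proves \eqref{pZ}.

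The chain rule $\nabla[H]=\mu[\cD H]$ and \eqref{basic} show that, for any profile $H$,
\begin{equation}\label{subst}
H=O(h)\quad\Longrightarrow\quad\|[H]\|_{n,\mu}\lesssim\mu^\kappa h.
\end{equation}
Thus \eqref{sizes} and \eqref{U} yield
\[
\|U-v\|_\infty\lesssim\eta_0\nu+a_0,\qquad\|U-v\|_{H^{-1}}\lesssim\eta_0+a_0/\mu,\qquad\|\nabla U\|_{K,\mu}\lesssim\delta/\tau+a_0\mu^{1+\kappa}.
\]
Since $\eta_0\nu=a_0^2\tau\nu\le a_0$, estimate \eqref{pU} follows from \eqref{par2}.

\subsection{Estimates on the defect}\label{defect}

Call a profile \emph{negligible} if it is $O(\lambda^C\delta^m)$ with an exponent $C$ depending only on $d$. The residual in \eqref{resid} is negligible. Put $\bar D_t=\partial_t+\bar u\cdot\nabla$. By \eqref{sys2} and \eqref{resid}, the function $\bar D_t\phi=\nu^{-1}D_t\varphi+z\cdot\xi$ is negligible.

The profile $\bar D_tR$ is negligible too. Indeed, $\partial_t\xi$ and $\partial_tV$ are $O(\lambda^C)$ by their equations and \eqref{v}. In each term of $\partial_tR$, only one factor carries the time derivative, and each of the $m$ operators $B$ still contributes $\nu/\mu$.

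For a profile $H$ and a function $f$ we have
\[
\bar D_t[H]=[\bar D_tH+\mu(\bar D_t\phi)\partial_\theta H],\qquad\bar D_t\nabla f=\nabla\bar D_tf-(\nabla\bar u)^T\nabla f.
\]
Apply these to $[W]=[V+R]-\mu^{-1}\nabla[q]$. We obtain
\begin{equation}\label{DW}
\bar D_t[W]\equiv[\bar D_tV+(\nabla\bar u)^T\cD q],
\end{equation}
where $\equiv$ means equality up to a gradient and a term $[H]$ with $H$ negligible.

By Lemma~\ref{algebra},
\begin{align*}
\partial_tU+U\cdot\nabla U={}&a\chi'[W]+\Big(\bar D_t\bar u+a^2\chi^2\dv\langle W\otimes W\rangle\Big)\\
&+a\chi\Big(\bar D_t[W]+[W]\cdot\nabla\bar u+a\chi\big[Q-\langle Q\rangle\big]\Big).
\end{align*}
By \eqref{ident}, the first parenthesis equals, up to a gradient,
\[
\dv\big(F_v+\eta D_tZ+\cT\cN(v,\eta Z)+a^2\chi^2\,\cT\langle W\otimes W\rangle\big).
\]
Since $a^2=\eta/\tau$, this is $\equiv\dv F_v$ by \eqref{sys1} and \eqref{resid}. The second parenthesis is $\equiv0$ by \eqref{DW}, \eqref{sys3} and \eqref{resid}. Hence, for some pressure $P$ and some negligible $H$,
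\[
\partial_tU+U\cdot\nabla U+\nabla P=\dv\big(F_v+a\mu^{-1}\chi'[\Psi]\big)+[H].
\]
Integration over $\T^d$ shows that $[H]$ has zero mean. Therefore $U$ has the defect
\[
F_{il}=(F_v)_{il}+a\mu^{-1}\chi'[\Psi_{il}]+\partial_l\Delta^{-1}[H_i].
\]
Now fix $m\ge(M+C+1)/\gamma$. Then \eqref{subst}, \eqref{par2} and $F_v=O(\lambda^{-M})$ give \eqref{pF}. This completes the proof of Lemma~\ref{pulse}.\qed

\subsection{Cancellation of the jump}

A \emph{round} consists of $N$ consecutive pulses, one for each pair $(e_j,k_j)$.

\begin{lemma}\label{round}
Let $[t_1,t_1+N\tau]\subset I$, let $0<\eta\le\eta_0$, and let $Z_{\rm in}=O(1)$ be skew-symmetric. There is a round on this interval that starts from $v+\eta\dv Z_{\rm in}$ and ends at $v+\delta\eta\dv Z_{\rm out}$, with $Z_{\rm out}=O(1)$ skew-symmetric.
\end{lemma}

\begin{proof}
Put $y=\dv Z_{\rm in}$. Replacing $Z_{\rm in}$ by $\cT Z_{\rm in}$ does not change $y$, so we may assume $Z_{\rm in}=\cS y$. The symmetric matrix $S_{il}=\Delta^{-1}(\partial_ly_i+\partial_iy_l)$ is $O(1)$ and has divergence $y$. Hence $\cT S=Z_{\rm in}$.

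Write $S=\sum_jc_j\,e_j\otimes e_j$ and let $c_0=1+\max_j\|c_j\|_\infty$. Define $A_j$ and $g_j$ by
\[
D_tA_j=0,\qquad A_j(t_1)=(c_0+c_j)^{1/2},\qquad g_j=\cT(A_j^2\,e_j\otimes e_j).
\]
Then $A_j,g_j=O(1)$, and \eqref{comm} gives $D_tg_j=O(\delta/\tau)$. Since $\cT$ annihilates constants, $\sum_jg_j(t_1)=Z_{\rm in}$.

Apply Lemma~\ref{pulse} on the $N$ consecutive intervals, with amplitudes $A_j$ and cutoffs $\chi_j$. Each pulse starts from the final value of $Z$ in the previous one. By \eqref{pZ}, the field
\[
Z(t)-\sum_{j=1}^N\Big(1-\tau^{-1}\int_{t_1}^t\chi_j^2\Big)g_j(t)
\]
has material derivative $O(\delta/\tau)$. It vanishes at $t_1$, so it is $O(\delta)$ by \eqref{tr}. At the end of the round, each coefficient in the sum lies between $0$ and $2\tau'/\tau\le2\delta$. Thus $Z=O(\delta)$ there, and we take $Z_{\rm out}=\delta^{-1}Z$.
\end{proof}

Start at $t_0$ with $\eta=\eta_0$ and $Z_{\rm in}=-\eta_0^{-1}\cM_\nu Z_{\rm old}$, which is $O(1)$ by \eqref{J2} and \eqref{moll}. Perform $K$ rounds, multiplying $\eta$ by $\delta$ after each. They end at $t_*=t_0+KN\tau$, which lies in the first half of $I$ for large $\lambda$. We obtain a continuous, piecewise smooth $U$ on $[t_0,t_*]$ that satisfies \eqref{pU} and \eqref{pF}, where $\chi$ now denotes the sum of all the cutoffs. At the endpoints,
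\[
U(t_0)-u(t_0-)=(v-u)(t_0)+\dv(Z_{\rm old}-\cM_\nu Z_{\rm old}),\qquad U(t_*)-u(t_*)=(v-u)(t_*)+\delta^K\eta_0\dv Z_{\rm out}.
\]
Hence \eqref{v} gives
\begin{equation}\label{ends}
\|\cS(U(t_0)-u(t_0-))\|_{K,\mu}+\|\cS(U(t_*)-u(t_*))\|_{K,\mu}\lesssim\lambda^{-M}.
\end{equation}

\subsection{Conclusion}

Divide $[t_0,t_*]$ into \emph{steps} of length between $2\mu^{\beta-1}$ and $3\mu^{\beta-1}$. On each step, let $u^1$ be the Euler flow that agrees with $U$ at the left endpoint. Outside $[t_0,t_*)$, put $u^1=u$. The new breaks are the endpoints of the steps.

Call a step \emph{active} if it meets $\operatorname{supp}\chi'$. Since $\tau'=\mu^\sigma\mu^{\beta-1}$, there are $\lesssim\mu^\sigma$ active steps, and the last step is not active. By \eqref{pU}, Lemma~\ref{glue} applies on every step with $H=C\delta\mu^{1-\beta}$. Using \eqref{pF} and $\lambda^{-M}\lesssim\delta\mu^{-2}$, we get
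\begin{equation}\label{final}
\|\nabla u^1\|_{K,\mu}\lesssim\delta\mu^{1-\beta},\qquad
\|\cS(U-u^1)\|_{K,\mu}\lesssim
\begin{cases}\delta\mu^{-1-\beta-\sigma}&\text{on active steps},\\ \lambda^{-M}&\text{on the other steps}.\end{cases}
\end{equation}
Combining \eqref{v}, \eqref{pU} and \eqref{final}, we find on $I$
\[
\|u^1-u\|_\infty\lesssim\delta\mu^{-\beta},\qquad\|\nabla u^1\|_{K,\mu}\lesssim\delta\mu^{1-\beta},\qquad\|u^1-u\|_{H^{-1}}\lesssim\lambda^{-1-\beta}.
\]
This proves \eqref{incr} for large $\lambda$.

It remains to assign levels. At the right endpoint $t$ of an active step, the jump is $U(t)-u^1(t-)$. By \eqref{final}, this break has level $\mu$, and its window lies inside the next step.

At every other new break, including $t_0$ and $t_*$, estimates \eqref{ends} and \eqref{final} show that the jump is $\dv Z$ with $Z$ skew-symmetric and
\[
\|Z\|_{K,\lambda_*}\le\|Z\|_{K,\mu}\lesssim\lambda^{-M}=\lambda_*^{-2}.
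\]
Since $\beta+\sigma<1$, condition \eqref{J2} holds at level $\lambda_*$. Condition \eqref{J1} holds because $\lambda_*\ge\mu$. The window is shorter than a step, so it lies in $I$ and contains no other break.

There are at most $\mu+1\lesssim\lambda^2$ new breaks. By \eqref{par2},
\[
\sum\nolimits_i\lambda_i^{-s}\lesssim\mu^{\sigma-s}+\lambda^2\lambda_*^{-s}\le\delta^2\lambda^{-s}+\lambda^{-2}.
\]
This gives \eqref{count} for large $\lambda$, and Proposition~\ref{main} is proved.\qed

\section{Proof of Theorem~\ref{thm3}}\label{s5}

Add the term $\varepsilon\cL u$, with $0\le\varepsilon\le1$, to the definitions of broken solution and defect. We first show that Proposition~\ref{main} holds uniformly in $\varepsilon$ under the additional assumption
\begin{equation}\label{bomega}
b\omega\le1-\beta.
\end{equation}
This assumption gives $\nu^\omega\le\mu^\omega\lesssim\delta/\tau$.

\medskip
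\noindent{\bf Gluing and mollification.}
The local theory is unchanged, since $\cL$ has a favorable sign in Sobolev energy estimates. For functions of $x$, estimate \eqref{tr} holds with $D_t+\varepsilon\cL$ in place of $D_t$. For $n=0$, this follows from the maximum principle applied to $f$ and to $(f(x+y)-f(x))/|y|^\kappa$. The latter function solves a transport equation in $(x,y)$ with diffusion $\varepsilon\cL$ in $x$ and a zero order coefficient bounded by $C\|\nabla v\|_\infty$. Higher derivatives are treated as before. As $\cL$ commutes with $\nabla$, $\cS$ and $\cM_\nu$, Lemma~\ref{glue} and the formula for $F_v$ remain valid.

\medskip
\noindent{\bf The action of $\cL$ on a wave.}
Let $\Gamma\colon\mathbb R^d\to\mathbb R^d$ be the kernel with Fourier transform $-i\zeta|\zeta|^{\omega-2}(1-\vartheta(\zeta))$. This is a smooth symbol of order $\omega-1<0$, so $\int(1+|y|)^n|\Gamma(y)|\,\mathrm dy<\infty$ for every $n$. Comparing symbols, we have
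\[
\cL f=\cL\cM_\mu f+\mu^{\omega-1}\int_{\mathbb R^d}\Gamma(y)\cdot\nabla f(x-y/\mu)\,\mathrm dy.
\]
It follows that $\cL[W]=\cL\cM_\mu[W]+[\mathcal AW]$, where
\[
\mathcal AW(x,\theta):=\mu^\omega\int_{\mathbb R^d}\Gamma_l(y)\,(\cD_lW)\Big(x-\frac y\mu,\ \theta-\int_0^1y\cdot\xi\Big(x-\frac{hy}\mu\Big)\mathrm dh\Big)\mathrm dy.
\]
The shift in $\theta$ does not depend on $\theta$, so $\langle\mathcal AW\rangle=0$. For admissible $Y$ the shift is $O(|y|)$. The chain rule then produces only powers of $1+|y|$, which are absorbed by $\Gamma$. Hence $\mathcal AW=O(\mu^\omega)$. By the mean value theorem in the shift, a change of size $O(h_2)$ in $(\varphi,V)$ changes $\mathcal AW$ by $O(\mu^\omega h_2)$.

The term $\cL\cM_\mu[W]$ is very small. Write $W=\sum_{l\ne0}W_l(x)e^{il\theta}$. For $|\zeta|\le\mu/4$, the phase $l\mu\phi-\zeta\cdot x$ has gradient of modulus at least $|l|\mu/4$. Moreover $W_l,\xi=O(1)$. Each integration by parts therefore gains a factor $\nu/(|l|\mu)$, and
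\[
\Big|\int_{\T^d}W_l\,e^{i(l\mu\phi-\zeta\cdot x)}\,\mathrm dx\Big|\lesssim(\delta/|l|)^m.
\]
Summing over $l$ and $\zeta$ gives $\|\cL\cM_\mu[W]\|_{K,\mu}\lesssim\mu^{d+2}\delta^m$.

\medskip
\noindent{\bf The modified pulse.}
Add $-\varepsilon\cL Z$ to the right side of \eqref{sys1} and $-\varepsilon\mathcal AW$ to that of \eqref{sys3}. Splitting the singular integral for $\cL$ at distance $1/\nu$ gives $\|\cL Z\|_{n,\nu}\lesssim\nu^\omega\|Z\|_{n+1,\nu}$. So both new terms are $O(\delta/\tau)$, and \eqref{Phi} and \eqref{Lip} still hold. In Section~\ref{defect}, they cancel $\varepsilon\cL(U-v)$ up to the term $\varepsilon a\chi\cL\cM_\mu[W]$. We add this term to $[H]$ and increase $m$. Thus Lemma~\ref{pulse} holds as stated, and the rest of Section~\ref{s4} is unchanged.

\medskip
\noindent{\bf The iteration.}
Assume $\beta_0<1-\omega$. In the proof of Theorem~\ref{approx}, we can then choose $\beta$ and $b$ so that \eqref{bomega} also holds. The initial rescaling turns the equation with $\varepsilon=1$ into the one with $\varepsilon=\Lambda^{-1/2}$, and the final rescaling restores $\varepsilon=1$. The time regularity follows as before, because $\|\cL u_\ell\|_\infty\lesssim\ell^{\beta_0-1}$. So Theorem~\ref{approx} holds for the velocity equation in \eqref{NS}. Apply it in dimension $d+1$ to
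\[
\tilde u=c(t)e^{-t}(\sin x_2,0,\dots,0,\sin x_2),
\]
with $c$ as in the proof of Theorem~\ref{thm2}. The first $d$ components of the solution give $u$, and the last gives $\rho$.\qed

\end{document}
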